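\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\Hyp}{\operatorname{Hyp}}

\title{Generic Ergodicity via Static Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider area preserving diffeomorphisms of a closed connected oriented surface. We show that each of them is a $C^1$ limit of $C^{1+\alpha}$ diffeomorphisms which have non-zero Lyapunov exponents and are Bernoulli on an invariant set of almost full area. On this set they are modeled by a Young tower. It follows that a $C^1$ generic area preserving diffeomorphism is ergodic, and in fact weakly mixing. This solves the $C^1$ version of the Oxtoby--Ulam problem in dimension two. We also prove that weakly mixing diffeomorphisms with non-zero exponents almost everywhere are $C^1$ dense.
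\end{abstract}

\maketitle

\section*{Introduction}

A smooth area preserving Anosov diffeomorphism is Bernoulli, but the torus is the only surface that carries one. Pesin's theory \cite{Pe} replaces uniform hyperbolicity by non-vanishing of the Lyapunov exponents, and Katok \cite{K79} used it to construct a Bernoulli diffeomorphism on every surface. Finer properties of such maps are usually obtained by inducing. Once a Young tower is available one can study equilibrium measures, the Bernoulli property and decay of correlations; see Young \cite{Yo}, Pesin--Senti--Zhang \cite{PSZ} and Shahidi--Zelerowicz \cite{SZ}. Climenhaga, Luzzatto and Pesin \cite{CLP} proved that every hyperbolic SRB measure of a surface diffeomorphism comes from a tower.

These results leave open how common this situation is (see \cite{PC}). Can an arbitrary area preserving map be perturbed so that a single tower accounts for nearly all of the area? Behind this lies the older question of whether a typical area preserving map is ergodic. Oxtoby and Ulam \cite{OU} answered it affirmatively for homeomorphisms, and KAM theory gives a negative answer in high regularity.

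In the $C^1$ topology the following is known. A generic area preserving map is transitive, by Bonatti and Crovisier \cite{BC}, and topologically mixing, by Abdenur and Crovisier \cite{AC}. Avila, Crovisier and Wilkinson \cite{ACW} proved that generic conservative maps with positive metric entropy are ergodic. On surfaces, however, a generic map is either Anosov or has zero exponents almost everywhere, by the theorem of Ma\~n\'e and Bochi \cite{Bo}. To our knowledge generic ergodicity has remained open outside the Anosov region, and thus on every surface other than the torus. The theorems of Berger and Turaev \cite{BT} on smooth perturbations, and the recent theorem on the standard map \cite{OA}, concern positivity of the entropy rather than ergodicity.

We answer both questions in the $C^1$ topology. Let $M$ be a closed connected oriented surface with an area form $\omega$ of total area one. Let $\D$ be the space of $C^1$ diffeomorphisms preserving $\omega$.

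\begin{TheoremA}
Let $0<\alpha<1$ and $\eta>0$. Every $f\in\D$ is a $C^1$ limit of $C^{1+\alpha}$ diffeomorphisms $g\in\D$ with the following property. There is an invariant set $\Lambda$ of area greater than $1-\eta$ on which $g$ has non-zero Lyapunov exponents and is Bernoulli. The normalized area on $\Lambda$ lifts to a Young tower.
\end{TheoremA}

\begin{TheoremB}
The weakly mixing diffeomorphisms form a residual subset of $\D$. In particular, a generic element of $\D$ is ergodic. Moreover, weakly mixing diffeomorphisms with non-zero Lyapunov exponents almost everywhere are dense in $\D$.
\end{TheoremB}

Our perturbations are random in space and constant in time. We compose a smooth map with independent small rigid motions, placed in disks of all dyadic sizes, and iterate the resulting diffeomorphism. An orbit segment that does not return close to its initial point meets the motion placed there only once, so this motion can be resampled. We deduce that exponents observed at a finite time persist for infinite time. This allows us to make most of the surface hyperbolic.

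The hyperbolic set may have many ergodic components, separated by invariant curves. A $C^1$ connecting lemma joins them, but an uncontrolled $C^1$ perturbation may destroy the exponents. We therefore prove a connecting lemma that uses only $O(1/\rho)$ disks of radius at most $\rho$. For such a perturbation the noise at scales below $\rho$ preserves the exponents, and the invariant manifolds of most points remain long.

Several ingredients have earlier sources. Estimates of recurrence for randomly perturbed maps go back to Kaloshin and Hunt \cite{KH}, and the stabilization of exponents by noise to Ledrappier and Young \cite{LY}. Exponents are created by a form of Furstenberg's argument \cite{Fu}. The passage from convergence of exponents to uniform Pesin estimates follows an idea of Buzzi, Crovisier and Sarig \cite{BCS2}, and Lemma \ref{lem:sard} is a version of the Sard lemma of \cite{RHTU2}. The connecting lemma follows the scheme of Pugh \cite{Pu}, Hayashi \cite{Ha} and Bonatti--Crovisier \cite{BC}. We prove it in full because we need its quantitative form.

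We do not treat higher dimensions. We also obtain neither $C^2$ approximating maps nor estimates on the tails of the towers, so no rate of mixing is claimed.

Section \ref{sec:def} introduces static noise, and Section \ref{sec:main} states the main results about it. Section \ref{sec:appl} applies them to obtain Theorems A and B. The proofs are in Section \ref{sec:proofs}.

\section{Area preserving maps and static noise}\label{sec:def}

We denote the area by $m$. We fix a Riemannian metric with area form $\omega$ and a finite atlas of area preserving charts, each of which extends to a larger chart. A \emph{disk} is a closed round disk in one of these charts. When the map $g$ is clear we write $x_i=g^ix$. We fix
$$\tfrac13\le\alpha<\beta<1.$$
It is enough to prove Theorem A for such $\alpha$.

\subsection{Exponents and homoclinic classes}
For $g\in\D$ let $\lambda(g,x)\ge0$ be the upper Lyapunov exponent. The lower one is $-\lambda(g,x)$. Put $\Hyp(g)=\{x:\lambda(g,x)>0\}$ and
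$$\lambda_n(g)=\frac1n\int\log\|Dg^n\|\,dm,\qquad
\lambda(g)=\inf_n\lambda_n(g)=\int\lambda(g,x)\,dm .$$
The function $\lambda$ is upper semicontinuous on $\D$.

A \emph{saddle} is a hyperbolic periodic orbit. We use the same letter for a saddle and for its continuation to nearby maps. A saddle is \emph{primitive} if $W^u(p)$ meets $W^s(gp)$ transversally for a point $p$ of it. The maps with a primitive saddle form an open set $\mathcal A\subset\D$.

If $g$ is $C^{1+\alpha}$ and $P$ is a saddle, its \emph{ergodic homoclinic class} is
$$H_g(P)=\{x\in\Hyp(g): W^u(x)\pitchfork W^s(P)\ne\emptyset,\ W^s(x)\pitchfork W^u(P)\neq\emptyset\}.$$
Here $W^u(x)$ and $W^s(x)$ are the Pesin manifolds, and $\pitchfork$ denotes the set of points of transverse intersection.

\subsection{Static noise}
Let $\delta_j=2^{-j}$ for $j\ge j_0$, where $j_0$ is large. For each $j$ choose a finite family of disks $B$ of radius $\delta_j$, called disks of \emph{level} $j$. We require that the concentric disks $\frac14B$ cover $M$, and that the family splits into a bounded number of classes of pairwise disjoint disks.

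To a disk $B$ with center $c$ and radius $\delta$ we attach a parameter $(v,t)\in[-1,1]^2\times[-1,1]$ and a smooth map $h_B\in\D$ supported in $B$. On $\frac12B$ it is the rigid motion
\begin{equation}\label{eq:motion}
h_B(z)=c+\operatorname{Rot}(\delta^\beta t)(z-c)+\delta^{1+\beta}v,
\end{equation}
and $\|D^i(h_B-\mathrm{id})\|\le C\delta^{1+\beta-i}$ for $i=0,1,2$. Such maps are obtained by composing and rescaling three fixed compactly supported Hamiltonian flows. The parameters of all disks are independent and uniformly distributed.

A countable compact set $O$ is \emph{thin} if, for some $C$ and all $j$, it is covered by $Cj$ balls of radius $\delta_j$. A disk is \emph{active} if it does not meet $O$. Let $\phi=\phi_{J,O}$ be the composition of the maps $h_B$ over all active disks of levels $j\ge J$. They are composed class by class, and smaller disks are applied first.

The $C^{1+\alpha}$ size of a class of level $j$ is $O(\delta_j^{\beta-\alpha})$. Hence the composition converges, and $\phi^{\pm1}$ are uniformly bounded in $C^{1+\alpha}$. They tend to the identity in $C^1$ as $J\to\infty$, uniformly in the parameters. We take $j_0$ so large that they are $2$-Lipschitz. At every point of $O$ we have $\phi(x)=x$ and $D_x\phi=I$.

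A \emph{noisy family} is a triple $(F,J,O)$, where $F\in\D$ is $C^\infty$, $J\ge j_0$ and $O$ is thin. Its \emph{realizations} are the maps $g=F\circ\phi_{J,O}$. Expectation over the parameters is denoted by $\E$.

\subsection{Typical maps}
Let $g$ be a realization of $(F,J_0,O)$ and let $J>J_0$. Then $g=G_J\circ\phi_{J,O}$, where the smooth map $G_J$ involves only the levels below $J$. The maps $G_J$ are bounded in $C^{1+\alpha}$ and converge to $g$ in $C^1$. We call $g$ \emph{typical} if:

\textbf{(T1)} $g$ has at most countably many periodic points;

\textbf{(T2)} the mean of $\lambda$ over the family $(G_J,J,O)$ tends to $\lambda(g)$ as $J\to\infty$.

A \emph{typical map} is a typical realization of some noisy family. Almost every realization is typical (Lemma \ref{lem:typ}).

\section{Main results}\label{sec:main}

\subsection{Conditions on families and sequences}
We use the following condition on a noisy family $(F,J,O)$.

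\textbf{(N)} For each $j\ge J$ the inactive disks of level $j$ have total area at most $\delta_j^{1/2}$.

For a given thin set it holds when $J$ is large.

Let $\Theta_g(x)$ be the smallest number such that
$$|\exp_{gx}^{-1}g(\exp_x\xi)-D_xg\,\xi|\le\Theta_g(x)|\xi|^{4/3}$$
whenever $|\xi|\sup\|Dg\|$ is less than half the injectivity radius. We say that $C^{1+\alpha}$ maps $g_k\in\D$ converge \emph{regularly} to a $C^{1+\alpha}$ map $g$ if:

\textbf{(C1)} $g_k\to g$ in $C^1$;

\textbf{(C2)} $\lambda(g_k)\to\lambda(g)$;

\textbf{(C3)} $\int\log^+(\Theta_{g_k}/C)\,dm\to0$ for some constant $C$.

The H\"older norms of $Dg_k$ are allowed to be unbounded.

\subsection{Statements of main results}
The first result compares finite and infinite time. Its constant does not depend on the modulus of continuity of $DF$.

\begin{theorem}\label{thm:finite}
There are $\theta\in(0,1)$ and $\sigma>0$, and for each $L$ a constant $C$, with the following property. Let $(F,J,O)$ satisfy \textbf{(N)} and $\|DF^{\pm1}\|\le L$. Let $n\ge J^\sigma$ be a power of two. Then:
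\begin{enumerate}
\item $\E\,m\{x:d(g^px,x)<\exp(-n^\theta)\}\le Cn^{-3}$ for $1\le p\le n$;
\item $\E\big(\lambda_n(g)-\lambda(g)\big)\le Cn^{\theta-1}$.
\end{enumerate}
\end{theorem}

The next result creates hyperbolicity.

\begin{theorem}\label{thm:create}
Let $g$ be typical and let $\eta>0$. Every neighborhood of $g$ in $\D$ contains a typical map $g'$ with $m(\Hyp(g'))>1-\eta$ and $\lambda(g')>\lambda(g)-\eta$.
\end{theorem}

The following two results allow us to merge ergodic components.

\begin{theorem}\label{thm:cont}
If $g_k$ converges regularly to $g$, then $m\big(H_g(P)\setminus H_{g_k}(P)\big)\to0$ for every saddle $P$ of $g$.
\end{theorem}

\begin{theorem}\label{thm:connect}
Let $P$ and $Q$ be distinct saddles of a typical map $g$. There are typical maps $g_k$, converging regularly to $g$, for which $W^u(P)\pitchfork W^s(Q)\neq\emptyset$.
\end{theorem}

Together they give our principal statement.

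\begin{theorem}\label{thm:giant}
Let $g\in\mathcal A$ be typical and let $\eta>0$. Every neighborhood of $g$ in $\D$ contains a typical map $g'\in\mathcal A$ with $\lambda(g')>\lambda(g)-\eta$ which is Bernoulli on an invariant subset of $\Hyp(g')$ of area greater than $1-\eta$.
\end{theorem}

The assumption $g\in\mathcal A$ serves only to exclude a cyclic factor. Without it the proof gives an ergodic component of area greater than $1-\eta$.

\section{Application: Young towers and generic diffeomorphisms}\label{sec:appl}

\subsection{Young towers}
Smooth maps are dense in $\D$ by Zehnder's theorem \cite{Ze}. Taking $J$ large and $O=\emptyset$, we see that typical maps are dense as well. By Abdenur and Crovisier \cite{AC}, a generic element of $\D$ has a primitive saddle. Hence typical maps in $\mathcal A$ are dense, and Theorem \ref{thm:giant} gives the first assertion of Theorem A.

The normalized area on $\Lambda$ is an ergodic hyperbolic SRB measure. By \cite{CLP}, every such measure of a $C^{1+\alpha}$ surface diffeomorphism lifts to a Young tower. This proves Theorem A.

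\subsection{Generic diffeomorphisms}
For a continuous function $u$ on $M\times M$ put
$$V_u(g)=\inf_{n\ge1}\Big\|\frac1n\sum_{i<n}u\circ(g\times g)^i-\int u\,d(m\times m)\Big\|_{L^1}.$$
This function is upper semicontinuous on $\D$. It equals the $L^1$ distance between the mean of $u$ and the conditional expectation of $u$ on the invariant sets. Thus $g$ is weakly mixing if and only if $V_u(g)=0$ for all $u$ in a fixed countable dense set. If $g$ is Bernoulli on a set $\Lambda$ of area greater than $1-\eta$, then $g\times g$ is ergodic on $\Lambda\times\Lambda$, and so $V_u(g)\le8\eta\sup|u|$.

For $c\in\R$ let $\mathcal X_c$ be the closure in $\D$ of the set of typical $g\in\mathcal A$ with $\lambda(g)>c$. It is a Baire space. By Theorem \ref{thm:giant}, each open set $\{V_u<1/k\}$ meets $\mathcal X_c$ in a dense subset. So the weakly mixing maps are residual in $\mathcal X_c$.

For $c<0$ we have $\mathcal X_c=\D$, which gives the first assertion of Theorem B. By Theorem \ref{thm:create}, every non-empty open subset of $\D$ meets $\mathcal X_c$ for some $c>0$. On $\mathcal X_c$ we have $\lambda\ge c$ by upper semicontinuity. An ergodic map in $\mathcal X_c$ therefore has non-zero exponents almost everywhere. This proves Theorem B.

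\section{Proofs}\label{sec:proofs}

The letter $C$ denotes constants whose value may change from line to line.

\subsection{Preliminaries}
We use the following facts about a $C^{1+\alpha}$ map $g\in\D$. Each also holds with stable and unstable objects exchanged and time reversed.

\textbf{(P1)} (See \cite{BP}.) For almost every $x\in\Hyp(g)$, the set $W^u(x)$ is an injectively immersed $C^1$ line tangent at $x$ to the Oseledets line $E^u(x)$. Every compact arc $I\subset W^u(x)$ satisfies
$$\limsup_{n\to\infty}\tfrac1n\log\operatorname{diam}g^{-n}I\le-\lambda(g,x).$$
By recurrence, the backward iterates of either branch of $W^u(x)$ have diameters that do not tend to zero.

\textbf{(P2)} (Absolute continuity, see \cite{BP}.) Up to a null set, $\Hyp(g)$ is a countable union of compact sets $\Lambda$ of the following kind. In some smooth chart the local stable manifolds of the points of $\Lambda$ form a $C^1$ compact family of disjoint graphs over a common horizontal interval. The holonomies between vertical lines are absolutely continuous with uniformly bounded Jacobians. For almost every $x\in\Lambda$, the manifold $W^s(x)$ is a union of preimages of such graphs through points $x_n\in\Lambda$, $n\ge0$.

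\textbf{(P3)} (Katok \cite{K80}; see also \cite{BCS1}.) Up to a null set, $\Hyp(g)$ is the union of the countably many classes $H_g(P)$.

\textbf{(P4)} (Inclination lemma, see \cite{BCS1}.) For almost every $x\in H_g(P)$, the manifold $W^s(P)$ accumulates in $C^1$ on every compact arc of $W^s(x)$. If $W^u(P)\pitchfork W^s(Q)$ and $W^u(Q)\pitchfork W^s(P)$ are both non-empty, then $H_g(P)=H_g(Q)$.

\textbf{(P5)} If $m(H_g(P))>0$, then $g$ is ergodic on $H_g(P)$ \cite{RHTU1}. If all powers of $g$ are ergodic on an invariant subset of $\Hyp(g)$ of positive area, then $g$ is Bernoulli on it \cite{Pe}.

We also use two forms of the maximal ergodic theorem for an area preserving map $T$. If $b\ge0$, then the set where some Birkhoff average of $b$ exceeds $a$ has area at most $a^{-1}\int b\,dm$. For any set $A$, the set of $x\in A$ at which some Birkhoff average of $1_A$ is less than $\tau$ has area at most $\tau$. The second form follows from Hopf's maximal inequality applied to $\tau-1_A$.

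\subsection{Proof of Theorem \ref{thm:finite}}\label{sec:finite}

\subsubsection{Resampling a disk}
For $x\in M$ and $j\ge J$ choose measurably a disk $B=B_j(x)$ of level $j$ with $x\in\frac14B$. Suppose that $B$ is active, and put $\delta=\delta_j$. Write
$$\phi=\phi^-\circ h_B\circ\phi^+ .$$
The map $\phi^+$ moves points by $O(\delta^{1+\beta})$, so $y=\phi^+(x)$ lies in $\frac12B$. Put
$$g_B=F\circ\phi^-\circ\phi^+,\qquad T_n=g_B^{\,n-1}\circ F\circ\phi^- .$$
The point $y$ and the area preserving maps $g_B$, $T_n$ do not depend on the parameter $(v,t)$ of $B$.

There is $C_1\ge1$ such that $g=g_B$ near every point at distance at least $C_1\delta$ from $x$. Consequently,
\begin{equation}\label{eq:resample}
g^n=T_n\circ h_B\circ\phi^+\ \text{ near }x,\quad\text{if }d(x_i,x)\ge C_1\delta\text{ for }0<i<n .
\end{equation}

\begin{lemma}\label{lem:typ}
Almost every realization of a noisy family is typical.\end{lemma}

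\begin{proof}
Condition \textbf{(T2)} is the martingale convergence theorem for the bounded random variable $\lambda(g)$.

For \textbf{(T1)}, let $x\notin O$ have least period $n$. For large $j$ the disk $B=B_j(x)$ is active and \eqref{eq:resample} applies. By \eqref{eq:motion}, $x$ solves the equation
$$\delta^{1+\beta}v=T_n^{-1}(x)-c-\operatorname{Rot}(\delta^\beta t)(\phi^+(x)-c).$$
The right side is a $C^1$ map of $x$ with values in $\R^2$, and it does not depend on $v$. By Sard's theorem, for almost every $v$ the equation has at most countably many solutions. There are countably many pairs $(B,n)$, and $O$ is countable.
\end{proof}

\subsubsection{Proof of Statement (1)}
Choose $\gamma\in(1+\beta,2)$ and $\theta\in(\log_2\gamma,1)$. Put
$$\sigma=\frac2{\theta-\log_2\gamma},\qquad R(n,r)=\max_{1\le p\le n}\E\,m\{x:d(x_p,x)<r\}.$$
Let $\delta=\delta_j$ with $j\ge J$, and let $r\le C_1\delta$. If $d(x_p,x)<r$, then one of the following holds.
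\begin{enumerate}
\item[(a)] The disk $B_j(x)$ is inactive. By \textbf{(N)}, such points form a set of area at most $\delta^{1/2}$.
\item[(b)] The disk is active and $d(x_i,x)\ge C_1\delta$ for $0<i<p$. By \eqref{eq:resample}, $h_B(y)$ lies in the preimage under $T_p$ of the ball of radius $r$ about $x$. This set has area $O(r^2)$ and does not depend on $v$. By \eqref{eq:motion}, the probability is at most $Cr^2\delta^{-2-2\beta}$.
\item[(c)] $d(x_q,x)<C_1\delta$ for some $0<q<p$. If $q\le p/2$, then $x$ makes a close return at time $q$. Otherwise $d(x_p,x_q)<2C_1\delta$, so $x_q$ makes a close return at time $p-q<p/2$.
\end{enumerate}
Since $g$ preserves area, we obtain
$$R(2n,r)\le\delta^{1/2}+Cr^2\delta^{-2-2\beta}+2nR(n,2C_1\delta).$$
The same bound without the last term holds for $R(1,r)$.

Suppose that $r^{1/\gamma}\le\delta_J$, and choose $j$ with $\frac12r^{1/\gamma}<2C_1\delta_j\le r^{1/\gamma}$. Then $j\ge J$, and $r\le C_1\delta_j$ because $j_0$ is large. With $\kappa=\min\{\frac14,\,2-2(1+\beta)/\gamma\}>0$ we get
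$$R(1,r)\le Cr^\kappa,\qquad R(2n,r)\le Cr^\kappa+2nR(n,r^{1/\gamma}).$$
By induction on $k$,
\begin{equation}\label{eq:ind}
R(2^k,r)\le C(k+1)2^{k^2}r^{\kappa\gamma^{-k}}\quad\text{whenever }r^{\gamma^{-k-1}}\le\delta_J .
\end{equation}
Take $n=2^k\ge J^\sigma$ and $r=r_n:=\exp(-n^\theta)$. Then $r^{\gamma^{-k}}=\exp(-n^{2/\sigma})$ and $n^{2/\sigma}\ge J^2\geq 2J$. So \eqref{eq:ind} applies, and its right side is at most $Cn^{-3}$.

\subsubsection{Proof of Statement (2)}
Consider the defect
$$\Delta_n(x)=\log\|D_{x_{-n}}g^n\|+\log\|D_xg^n\|-\log\|D_{x_{-n}}g^{2n}\|.$$
We have $0\le\Delta_n\le Cn$ and $\int\Delta_n\,dm=2n(\lambda_n-\lambda_{2n})$.

Choose $\delta=\delta_j$ with $\frac12r_n<C_1\delta\le r_n$; then $j\ge J$. Call $x$ \emph{good} if $B=B_j(x)$ is active and $d(x_i,x)\ge C_1\delta$ for $0<|i|\le n$. By Statement (1) and \textbf{(N)}, the other points form a set of expected area $O(n^{-2})$.

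Let $x$ be good and put $y'=h_B(y)$. The last $n$ steps of the past of $x$ are steps of $g_B$. Using the chart of $B$ at $y$ and $y'$, we get from \eqref{eq:resample}
$$D_{x_{-n}}g^{2n}=A^+(y')\operatorname{Rot}(\delta^\beta t)A^-,$$
where
$$A^+(y')=D_{y'}T_n,\qquad A^-=D_x\phi^+\,D_{g_B^{-n}x}\,g_B^n .$$
Neither $A^-$ nor the function $A^+(\cdot)$ depends on $(v,t)$. Their norms agree with $\|D_{x_{-n}}g^n\|$ and $\|D_xg^n\|$ up to bounded factors.

Let $s(y')$ be the angle from the direction most expanded by $A^+(y')$ to the major axis of the image of the unit disk under $A^-$. Then
\begin{equation}\label{eq:cos}
\Delta_n(x)\le C-\log\big|\cos\big(\delta^\beta t+s(y')\big)\big| .
\end{equation}
The right side is non-negative, and it is defined whether or not $x$ is good.

Condition on all parameters except $(v,t)$. By \eqref{eq:motion}, the pair $(y',t)$ has density at most $C\delta^{-2-2\beta}$, supported in $\{|y'-y|\le3\delta^{1+\beta}\}\times[-1,1]$. Integrating first in $t$, we see that the right side of \eqref{eq:cos} has mean at most $C\log(1/\delta)\le Cn^\theta$.

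Therefore $\E(\lambda_n-\lambda_{2n})\le Cn^{\theta-1}$. Summing over $n,2n,4n,\dots$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:create}}

\subsubsection{Choice of constants}
Put $\zeta=\eta/20$. Shrink the given neighborhood $\mathcal U$ so that the derivatives of its elements are uniformly bounded and $\lambda<\lambda(g)+\zeta$ on it.

Choose $J$ large, put $G=G_J$, and let $n_0$ be the least power of two with $n_0\geq J^\sigma$. We may assume that \textbf{(N)} holds, that the bound in Theorem \ref{thm:finite}(2) at $n_0$ is less than $\zeta$, and, by \textbf{(T2)}, that $\E\lambda(G\phi)>\lambda(g)-\zeta$. Here $\phi=\phi_{J,O}$. We may also assume that the maps $G\phi$ lie in a compact subset of $\mathcal U$.

Choose $\varepsilon>0$ so small that, for every smooth $\Xi\in\D$ which is $\varepsilon$-close to the identity and for every $\phi$, the map $g'=G\,\Xi\,\phi$ belongs to $\mathcal U$ and satisfies $\lambda_{n_0}(g')>\lambda_{n_0}(G\phi)-\zeta$. Theorem \ref{thm:finite}(2), applied to the family $(G\Xi,J,O)$, gives
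\begin{equation}\label{eq:keep}
\E\lambda(g')>\lambda(g)-3\zeta\quad\text{for every such }\Xi .
\end{equation}

\subsubsection{A second noise}
In the square $[-\frac12,\frac12]^2$ consider the concentric \emph{inner square} of area $1-\zeta$. For small $s>0$ let
$$U=\begin{pmatrix}1&\zeta s\\0&1\end{pmatrix}.$$
For $A\in\{I,U,U^t\}$ and $v\in[-s,s]^2$ there is a smooth area preserving map of the square which is the identity near the boundary and equals $z\mapsto Az+v$ on the inner square. It is a composition of cut-off Hamiltonian flows, and it tends to the identity in $C^1$ as $s\to0$.

Choose finitely many disjoint coordinate squares of total area greater than $1-\zeta$. Given a large power of two $n$, divide them into square \emph{cells} of diameter less than $r_n/2$. In each cell place a rescaled copy of the above map, with $(A,v)$ chosen uniformly and independently. This defines a random map $\Xi$, independent of $\phi$. We fix $s$, independently of $n$, so that $\Xi$ is $\varepsilon$-close to the identity.

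Let $\pi$ be the unitary representation of $SL(2,\R)$ on $L^2(\R^2)$. We claim that
$$\varrho:=\big\|\tfrac13\big(\pi(I)+\pi(U)+\pi(U^t)\big)\big\|<1 .$$
Otherwise there are unit vectors $u_k$ with $\|\pi(A)u_k-u_k\|\to0$ for $A=U,U^t$. Project the measures $|u_k|^2dz$ to the projective line and take a weak limit. The limit is invariant under both $U$ and $U^t$. This is impossible, since the only invariant probability of each of these matrices is the point mass at its fixed line.

\subsubsection{Growth at time $n$}
Fix $\phi$ and let $x$ be distributed according to $m$. First consider the process in which a new independent copy of $\Xi$ is used at each step. All its positions have law $m$.

Call a step \emph{good} if the input $z$ of $\Xi$ lies in an inner square and its output $z'$ satisfies $|z'-z|_\infty\le(1-\zeta)s$, in the normalized coordinates of the cell. A step fails to be good with probability at most $4\zeta$. So with probability at least $1-8\zeta$, at least half of the first $n$ steps are good.

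At a good step the density of $z'$, given $z$ and $A$, is the same for the three values of $A$. Condition on all inputs and outputs, and on the parameters used at the steps that are not good. Then the matrices $A$ at the good steps are independent and uniform, while all other factors of the derivative are fixed.

Let $\Pi\in SL(2,\R)$ be the derivative after $n$ steps, written in orthonormal frames, and let $D$ be the unit disk. The set $\Pi D$ contains the disk of radius $\|\Pi\|^{-1}$, so
$$\|\Pi\|^{-2}\le\langle\pi(\Pi)1_D,1_D\rangle/\|1_D\|^2 .$$
When at least half of the steps are good, the conditional mean of the right side is at most $\varrho^{n/2}$. Put $c=\frac18\log(1/\varrho)$. It follows that $\|\Pi\|\le e^{cn}$ with probability at most $8\zeta+\varrho^{n/4}$.

The orbit of $x$ under the fixed map $g'=G\,\Xi\,\phi$ can be coupled with this process until some cell is entered for the second time. A second entrance before time $n$ forces $d(x_i,x_j)<r_n$ for some $0\le i<j<n$. By Theorem \ref{thm:finite}(1), applied for each $\Xi$, this has probability $O(1/n)$. Averaging over both $\Xi$ and $\phi$, we obtain
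\begin{equation}\label{eq:growth}
\E\,m\{x:\|D_x(g')^n\|\le e^{cn}\}\le8\zeta+\varrho^{n/4}+C/n .
\end{equation}

\subsubsection{Conclusion}
Let $Z=M\setminus\Hyp(g')$. By subadditivity, the integral of $\frac1n\log\|D(g')^n\|$ over the invariant set $\Hyp(g')$ is at least $\lambda(g')$. Its integral over $Z$ is therefore at most $\lambda_n(g')-\lambda(g')$. Hence
$$m(Z)\le m\{\|D(g')^n\|\le e^{cn}\}+c^{-1}\big(\lambda_n(g')-\lambda(g')\big).$$
The number $c$ does not depend on $n$. By \eqref{eq:growth} and Theorem \ref{thm:finite}(2), $\E\,m(Z)\le9\zeta$ for large $n$.

By \eqref{eq:keep}, the sum of the two non-negative variables $m(Z)$ and $\lambda(g)+\zeta-\lambda(g')$ has mean at most $13\zeta<\eta$. So for some $\Xi$ this sum is less than $\eta$ with positive probability over $\phi$. By Lemma \ref{lem:typ} we can choose such a $\phi$ for which $g'$ is typical. \qed

\subsection{Proof of Theorem \ref{thm:cont}}

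We first show that transversality is automatic.

\begin{lemma}\label{lem:sard}
Let $g\in\D$ be $C^{1+\alpha}$ and let $I$ be a $C^1$ arc. For almost every $x\in\Hyp(g)$, all intersections of $W^s(x)$ and of $W^u(x)$ with $I$ are transverse.
\end{lemma}

\begin{proof}
Applying the argument to each iterate of $I$, we need only treat the graphs of a family as in \textbf{(P2)}. By absolute continuity and Fubini's theorem, the graphs meeting a vertical segment of length $\ell$ cover an area at most $C\ell$.

Given $\varepsilon>0$, cut $I$ into arcs of a small length $\ell$. Suppose that one of them is tangent to a graph at a point $z$. This arc and all graphs that meet it have, near $z$, slopes within $\varepsilon$ of the slope at $z$. So these graphs cross a vertical segment of length $C\varepsilon\ell$ through $z$. Summing over the arcs, we see that the graphs tangent to $I$ cover an area at most $C\varepsilon$.
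\end{proof}

For $x\in\Hyp(g)$ let $e^u,e^s$ be unit vectors in the Oseledets lines. Put
$$U_i=|Dg^ie^u|,\qquad S_i=|Dg^ie^s| .$$
Given $\chi>0$ and $K\geq 1$, put $\kappa=\chi/30$. We call $x$ \emph{backward regular} if $|\omega(e^u,e^s)|\ge1/K$ and, for all $l\le i\le0$,
\begin{equation}\label{eq:reg}
\begin{gathered}
U_l\le Ke^{-\chi|l|},\qquad U_l\le Ke^{\kappa|l|}U_i,\\
U_lS_l\le Ke^{\kappa|l|},\qquad \Theta_g(x_l)\le Ke^{\kappa|l|}.
\end{gathered}
\end{equation}
We call $x$ \emph{regular} if it is backward regular for both $g$ and $g^{-1}$.

\begin{lemma}\label{lem:reg}
Let $g_k$ converge regularly to $g$ and let $\tau>0$. There are $\chi$ and $K$ such that, for all large $k$, the set $\Lambda_k$ of regular points of $g_k$ satisfies $m(\Hyp(g)\setminus\Lambda_k)\le9\tau$.
\end{lemma}

\begin{proof}
Choose $\chi_0>0$ with $m\{0<\lambda(g,x)\le2\chi_0\}<\tau$, and put $\chi=\tau\chi_0/2$. Choose $n$ so large that $\lambda_n(g)-\lambda(g)<\tau\kappa$, and that $\log\|Dg^n\|>\chi_0n+1$ on $\Hyp(g)$ outside a set of area $2\tau$.

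Let $k$ be large. Put $T=g_k^n$ and $\ell=\log\|DT\|\geq 0$. On $\Hyp(g_k)$ put
$$u=\log\|DT|E^u\|,\qquad s=\log\|DT|E^s\|,\qquad b=(\ell-u)+(\ell+s),$$
and put $b=2\ell$ elsewhere. Both terms of $b$ are non-negative. Hence on $\Hyp(g_k)$
\begin{equation}\label{eq:b}
u\ge\ell-b,\qquad -s\ge\ell-b,\qquad|u+s|\le b .
\end{equation}
By \textbf{(C1)} and \textbf{(C2)}, $\int b\,dm=2n(\lambda_n(g_k)-\lambda(g_k))<2n\tau\kappa$.

Apply the two maximal inequalities to $T^{\pm1}$, with the function $b$ and the set $\{\ell\ge\chi_0n\}$. Outside a subset of $\Hyp(g)$ of area $8\tau$ we get, for both signs and all $N\ge1$,
$$\sum_{j<N}b(T^{\pm j}x)\le\kappa nN,\qquad\sum_{j<N}\ell(T^{\pm j}x)\ge2\chi nN .$$
These bounds are incompatible with $b=2\ell$, so $x\in\Hyp(g_k)$. With \eqref{eq:b} they give the first three inequalities in \eqref{eq:reg}, for $g_k$ and for $g_k^{-1}$. The times between multiples of $n$ affect only $K$.

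They also show that a fixed iterate of $g_k$ multiplies the length of $e^u$ by at least $2$ and that of $e^s$ by at most $1$. This bounds the angle between $e^u$ and $e^s$ from below.

Finally let $w=\log^+(\Theta_{g_k}/C)$, with $C$ from \textbf{(C3)}. Then
$$\sum_{l\in\mathbb Z}m\{w>1+\kappa|l|\}\le(1+2/\kappa)\int w\,dm\longrightarrow0 .$$
Also $\Theta_{g_k^{-1}}(g_kx)\le C(1+\Theta_{g_k}(x))$. So the last inequality in \eqref{eq:reg} holds, for both maps, outside a set of area $\tau$.
\end{proof}

\begin{lemma}\label{lem:long}
Given $\chi$, $K$ and a bound on $\|Dg\|$, there are $r_0,C>0$ with the following property. For almost every backward regular point $x$, the manifold $W^u(x)$ contains an arc of points $\exp_x(ae^u+be^s)$ which runs from $a=-r_0$ to $a=r_0$ and satisfies $|b|\le C|a|^{4/3}$.
\end{lemma}

\begin{proof}
For $y\in W^u(x)$ put
$$\nu(y)=\sup_{i\le0}\frac{d(x_i,y_i)}{e^{\kappa|i|}U_i}.$$
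By \textbf{(P1)} the terms tend to zero uniformly on compact arcs, so $\nu$ is continuous along $W^u(x)$. Again by \textbf{(P1)}, it is unbounded on each branch.

Suppose that $\nu=\nu(y)$ is small. Write
$$\xi_i=\exp_{x_i}^{-1}y_i=a_i\,Dg^ie^u+b_i\,Dg^ie^s,\qquad \xi_l=Dg\,\xi_{l-1}+\epsilon_l .$$
Since $\chi/3=10\kappa$, the inequalities \eqref{eq:reg} give
$$|\epsilon_l|\le Ce^{\kappa|l|}\big(\nu e^{\kappa|l|}U_l\big)^{4/3}\le C\nu^{4/3}e^{-7\kappa|l|}U_l .$$
The form $\omega$ is invariant and $|\omega(e^u,e^s)|\ge1/K$. Hence
$$|a_l-a_{l-1}|\le K|\epsilon_l|S_l,\qquad|b_l-b_{l-1}|\le K|\epsilon_l|U_l .$$
Moreover $|b_i|\le K|\xi_i|U_i\to0$ as $i\to-\infty$. Summing, and using \eqref{eq:reg} again, we get $|a_i-a_0|\le C\nu^{4/3}$ and
$$|b_i|S_i\le C\nu^{4/3}\sum_{l\le i}e^{-7\kappa|l|}U_l^2S_i\le C\nu^{4/3}U_i .$$
Thus $\nu\le|a_0|+C\nu^{4/3}$ and $|b_0|\le C\nu^{4/3}$. For a suitable $\nu_0>0$, the inequality $\nu\le\nu_0$ therefore implies $\nu\le2|a_0|$ and $|b_0|\le C|a_0|^{4/3}$.

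Follow each branch of $W^u(x)$ until $\nu$ first equals $\nu_0$. Along the way $a_0$ vanishes only at $x$, and it has opposite signs on the two branches. At the ends $|a_0|\ge\nu_0/2$. We take $r_0=\nu_0/2$.
\end{proof}

We now prove the theorem. Fix $\tau$ and the sets $\Lambda_k$ of Lemma \ref{lem:reg}. Take $x\in H_g(P)$ outside a suitable null set, and let $k\to\infty$ through the indices with $x\in\Lambda_k$.

By the first inequality in \eqref{eq:reg}, any limit of the unstable lines of $g_k$ at $x$ is contracted exponentially by $Dg^{-n}$. So these lines converge to the unstable line of $g$. The same holds for the stable lines.

Use exponential coordinates $(a,b)$ at $x$ given by the Oseledets lines of $g$, and fix a small $r>0$. By Lemma \ref{lem:long}, for large $k$ the manifold $W^u_{g_k}(x)$ contains an arc that joins the left and right sides of $[-r,r]^2$ within $\{|b|<r/2\}$. By \textbf{(P4)}, the manifold $W^s_g(P)$ contains an arc that crosses this square from bottom to top within $\{|a|<r/2\}$. Compact arcs of $W^s(P)$ depend continuously on the map, so the same is true of $W^s_{g_k}(P)$ for large $k$.

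These two arcs intersect, and by Lemma \ref{lem:sard} the intersection is transverse. The same argument applies to $W^s_{g_k}(x)$ and $W^u_{g_k}(P)$. Hence $x\in H_{g_k}(P)$ for all large $k$ with $x\in\Lambda_k$. By dominated convergence,
$$\limsup_{k\to\infty}m\big(H_g(P)\setminus H_{g_k}(P)\big)\le9\tau .$$
Since $\tau$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:connect}}

We need a planar version of Pugh's linear lemma and a version of the topological towers of \cite{BC}.

\begin{lemma}\label{lem:pugh}
For $L>1$ and $\kappa>0$ there are $N$ and $E$ with the following property. Let $T_0=I,T_1,\dots,T_{N-1}\in SL(2,\R)$ satisfy $\|T_{k+1}T_k^{-1}\|\le L$. There is a matrix $B$ with singular values in $[1,E]$ such that every $z\in\R^2$ is a sum $z_0+\dots+z_{N-1}$ with
$$\sum_k|z_k|\le4|z|,\qquad|T_kBz_k|\le\kappa t_k|z| .$$
Here $t_k$ is the smaller singular value of $T_kB$.
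\end{lemma}

\begin{proof}
Put $n=\lceil2/\kappa\rceil$, $E=10L^{2n}$, $N_1=\lceil E^2/\kappa\rceil$ and $N=N_1+n$. If $\|T_k\|\le E$ for all $k<N_1$, take $B=I$, put $z_k=z/N_1$ for $k<N_1$, and let the other $z_k$ vanish.

Otherwise $\|T_l\|>E$ for some $l$ with $n<l<N_1$. Let $u,s$ be the unit vectors most expanded and most contracted by $T_l$. Define $Be_1=u$ and $Be_2=Es$. Then
\begin{align*}
|T_kBe_2|&\ge10|T_kBe_1|\quad\text{for }0\le k<n,\\
|T_kBe_1|&\ge10|T_kBe_2|\quad\text{for }l\le k<l+n .
\end{align*}
Let $v_k$ be the unit vector most contracted by $T_kB$. In the first range $|\langle v_k,e_2\rangle|\le\frac15$, so with a suitable sign $|v_k-e_1|\le\frac14$. In the second range likewise $|v_k-e_2|\le\frac14$.

Let $V_1,V_2$ be the averages of $v_k$ over the two ranges. Then $z=a_1V_1+a_2V_2$ with $|a_1|,|a_2|\le2|z|$. Take $z_k=a_1v_k/n$ in the first range, $z_k=a_2v_k/n$ in the second, and $z_k=0$ otherwise.
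\end{proof}

\begin{lemma}\label{lem:tower}
Let $g\in\D$, $N\ge1$ and $S=12(2N+1)$. Let $X$ be a closed invariant set. Let $Y\subset M\setminus X$ be compact and contain no periodic point of period at most $S$. There are finitely many open sets $W_a$ of arbitrarily small diameter such that:
\begin{enumerate}
\item the sets $g^k(\overline{W_a})$, $0\le k\le N$, are pairwise disjoint and miss $X$;
\item every $x\in Y$ has an iterate $x_j\in W:=\bigcup_aW_a$ with $0\le j<S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $Y$ by finitely many small disks $V$ such that $2V$ misses $X$ and the sets $g^j(2V)$, $0\le j\le S$, are disjoint. We treat the disks one at a time. Suppose that $W$ satisfies (1), and satisfies (2) for the previous disks.

Enlarge each $W_a$ slightly to a finite union of tiny open balls, preserving (1). For $x\in V$ the points $x_0,\dots,x_{S-1}$ are uniformly separated, so no two of them lie on the boundary of the same ball. The distances from three of these points to three given centers define a Lipschitz map $V\to\R^3$, whose image is a null set. Hence, for almost every choice of the radii, no $x\in V$ has three of these iterates on $\partial W$.

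Let $V'$ be the compact set of $x\in V$ none of whose first $S$ iterates lies in $W$. Each point of $V'$ has at most two of them in $\overline W$. Cover $V'$ by slightly enlarged open squares $\Omega$ of a fine grid. If the grid is fine enough, then $g^j(\overline\Omega)$ meets $\overline W$ for at most two $j\in[0,S)$. Split the squares into four classes, those in one class having disjoint closures.

Divide $[0,S)$ into twelve blocks of length $2N+1$, and assign three blocks to each class. For each $\Omega$ choose one of its three blocks in which the iterates of $\overline\Omega$ miss $\overline W$. Let $j(\Omega)$ be the middle of this block, and add the set $g^{j(\Omega)}(\Omega)$ to the collection. Then (2) holds on $V$. Property (1) persists by the choice of blocks and classes, because the iterates of $2V$ are disjoint.
\end{proof}

\begin{proposition}\label{prop:conn}
Let $g\in\D$ have at most countably many periodic points. Let $P\neq Q$ be saddles and let $\varepsilon>0$. There are $C_*,\rho_0>0$ and a neighborhood $\mathcal V$ of $g$ such that, for all $G\in\mathcal V$ and $\rho<\rho_0$, there is a smooth $\psi\in\D$ with the following properties.
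\begin{enumerate}
\item The map $\psi$ is $\varepsilon$-close to the identity in $C^1$. It is supported in at most $C_*/\rho$ disjoint disks of radii $R_i\le\rho$, and $\|D^2\psi\|\le1/R_i$ on the $i$-th disk.
\item The disks miss the saddles $P,Q$ of $G$. The map $G\circ\psi$ has an orbit of transverse intersection of $W^u(P)$ with $W^s(Q)$, which contains the centers of the disks.
\item For every $j\geq1$, the closure $O_*$ of this orbit is covered by $C_*(\rho^{-1}+j)$ balls of radius $\delta_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the tower.} There is $\varepsilon_1\in(0,1)$ with the following property. If $|x'-x|=\varepsilon_1R$ in a chart, then some smooth area preserving map, supported in the disk of radius $R$ about $x$, sends $x$ to $x'$ and satisfies the derivative bounds in (1). Let $w$ be the absolute constant of Step 2, and put
$$\Gamma=20/\varepsilon_1,\qquad\kappa=\tfrac12\Gamma^{-2w}.$$
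Take $N$ from Lemma \ref{lem:pugh}, where $L$ bounds $Dg$ in the charts, and put $S=12(2N+1)$.

The points of period at most $S$, together with $P\cup Q$, form a countable compact set. Its complement is connected. Choose in this complement small disjoint arcs $I^u\subset W^u(P)$ and $I^s\subset W^s(Q)$, and a smooth embedded path that crosses first $I^u$ and then $I^s$ transversally. Thicken the path to a thin rectangle $Y$. For $G$ near $g$, each horizontal segment of $Y$ crosses the continuations of $I^u$ and $I^s$ in this order.

Apply Lemma \ref{lem:tower} to $Y$ with $X=P\cup Q$. For each $a$, apply Lemma \ref{lem:pugh} to the matrices $T_k=Dg^k$ at a point of $W_a$, written in charts. Use the resulting matrix $B$ as a linear change of coordinates on $W_a$. If the sets $W_a$ and the neighborhood $\mathcal V$ are small, then for every $G\in\mathcal V$:
\begin{itemize}
\item the \emph{floors} $G^k(W_a)$, $0\le k<N$, are disjoint and miss a fixed neighborhood of $P\cup Q$;
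\item in the new coordinates, $\|DG^k-T_kB\|\le\kappa t_k$ on $W_a$;
\item every point of $Y$ enters a fixed compact set $W_0\subset W$ in fewer than $S$ steps of $G$.
\end{itemize}

\emph{Step 2: tiles.} Put $s=\rho/\max t_k$, the maximum being over all $a$ and $k$. In the new coordinates on $W_a$ let
$$r(c)=\min\{s,\operatorname{dist}(c,\partial W_a)/100\}.$$
Choose a maximal set of centers $c$ for which the balls $D(c,r(c)/5)$ are disjoint. The balls $D(c,r(c))$ are the \emph{tiles}.

The function $r$ is $\frac1{100}$-Lipschitz. Hence the balls $D(c,r(c)/2)$ cover $W_a$. For the same reason, $D(c,11r(c))$ meets $D(c',9r(c'))$ for at most $w$ centers $c'$, where $w$ is an absolute constant. For small $\rho$, every point within a fixed multiple of $s$ from a point of $W_0$ shares a tile with it.

A \emph{pseudo-orbit} is a sequence of pairs $(x_i,x_i')$ with $x_{i+1}=G(x_i')$. It is \emph{tiled} if for each $i$ either $x_i=x_i'\notin W$, or $x_i$ and $x_i'$ lie in a common tile. A pair of the second kind is a \emph{visit}. By the above there is $c_0>0$ with the following property. If $x'\in Y$ and $d(x,x')<c_0\rho$, then a tiled pseudo-orbit of length $S$ leads from $x$ to $G^Sx'$.

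\emph{Step 3: a short pseudo-orbit.} For a set $A$ put
$$A^+=A\cup\{x'\in Y:d(x',A)<c_0\rho\}.$$
Let $A_0=I^u$ and $A_{n+1}=A_n\cup G^S(A_n^+)$. Every point of $A_n$ is reached from $I^u$ by a tiled pseudo-orbit of length at most $nS$.

Suppose that $A_n^+$ misses $I^s$. Each horizontal segment of $Y$ meets $A_n$ at its crossing with $I^u$, and its crossing with $I^s$ is at distance at least $c_0\rho$ from $A_n$. Consider the supremum of the points of $A_n$ before the latter crossing. It is followed by an interval in $A_n^+\setminus A_n$ of length at least $c_1\rho$, where $c_1>0$ is fixed. By Fubini's theorem and invariance of area,
$$m(A_{n+1})\ge m(A_n^+)\ge m(A_n)+c_2\rho$$
for a fixed $c_2>0$. So $A_n^+$ meets $I^s$ for some $n\le1/(c_2\rho)$.

We obtain a tiled pseudo-orbit of length $O(1/\rho)$ from $W^u(P)$ to $W^s(Q)$. Extend it by true orbits in both directions. After a bounded number of steps these tails stay outside the floors, and they converge exponentially to $P$ and $Q$.

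\emph{Step 4: first shortcuts.} Assign a tile to each visit. If visits $i<j$ have the same tile, replace the part from $i$ to $j$ by the pair $(x_i,x_j')$. After finitely many such shortcuts, different visits have different tiles.

Consider a visit with tile $D(c,r)$ and jump $z=x_i'-x_i$, so that $|z|\le2r$. Write $z=\sum z_k$ as in Lemma \ref{lem:pugh}, and put $\zeta_k=x_i+z_0+\dots+z_{k-1}$. All these points lie in $D(c,9r)$. Replace the $N$ pairs that begin with this visit by the pairs
$$\big(G^k\zeta_k,\;G^k\zeta_{k+1}\big),\qquad0\le k<N .$$
The result is again a pseudo-orbit, and its pairs on the floors are exactly those just described.

Call $\ell=t_kr\le\rho$ the \emph{scale} of such a pair $(x,x')$. By Step 1,
$$|x'-x|\le\kappa t_k|z|+\kappa t_k|z_k|\le10\kappa\ell .$$
Moreover, the disk of radius $\ell$ about $x$ lies in $G^k(D(c,11r))$. So it is contained in the floor, and by Step 2 it contains the first points of at most $w$ pairs.

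\emph{Step 5: second shortcuts.} Attach to each pair $(x,x')$ on a floor the disk with center $x$ and radius $|x'-x|/\varepsilon_1$, which may be a single point. We treat the floors $k=0,\dots,N-1$ in turn. If the disks of two pairs $i<j$ on the same floor meet, replace the part from $i$ to $j$ by the pair $(x_i,x_j')$. On the other floors this only deletes pairs.

Each pair on the current floor results from merging a \emph{cluster} of pairs from Step 4. Suppose that a cluster has $n$ members, with largest scale $\ell$. We claim that $n\le w$, and that the union of all disks that have been attached to it and to its subclusters has diameter at most $\Gamma^n\kappa\ell$.

For $n=1$ this follows from Step 4. Suppose that two clusters merge, and let $d$ be the larger of their two diameter bounds. Their disks meet, so the union has diameter at most $2d$. The new disk has radius at most $2d/\varepsilon_1$, so the total diameter is at most $\Gamma d$. This proves the diameter bound. The new cluster has at most $2w$ members, so its diameter is less than $\ell$. Hence it lies in the disk of radius $\ell$ about a member of scale $\ell$. By Step 4 it has at most $w$ members, which proves the claim.

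In particular, all disks stay in their floors and have radius at most $\rho$. Each shortcut shortens the pseudo-orbit, so the procedure ends, and the remaining disks are disjoint.

\emph{Step 6: the perturbation.} In each non-degenerate disk use the map of Step 1 that sends $x$ to $x'$. Let $\psi$ be the composition of these maps. No disk contains a point $x_i$ other than its center. So the points $x_i$ form an orbit of $G\circ\psi$ in $W^u(P)\cap W^s(Q)$.

If this intersection is not transverse, add a small rotation in a tiny disk about a point of the backward tail. We choose this disk to miss the other disks, the rest of the orbit and the saddles. This makes the intersection transverse. Properties (1)--(3) now follow from Step 3.
\end{proof}

We now prove the theorem. Let $g$ be a typical realization of $(F,J_0,O)$. For each $k$, apply Proposition \ref{prop:conn} with $\varepsilon=1/k$. Choose $J=J_k\ge k$ so large that $G=G_J\in\mathcal V$, and that $\rho=\delta_J$ satisfies $\rho<\rho_0$ and $C_*\le\rho^{-1/8}$. Let $\psi$ and $O_*$ be given by the proposition. Consider the noisy family
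$$(G\circ\psi,\;J,\;O\cup O_*).$$
By Property (3), the set $O\cup O_*$ is thin and \textbf{(N)} holds for large $k$. The realizations $g'$ of this family converge to $g$ in $C^1$, uniformly in the parameters, as $k\to\infty$.

\emph{The connection.} The noise is the identity to first order on $O_*$. So $g'$ has the same heteroclinic orbit as $G\circ\psi$, with the same derivatives along it. The tangent lines to $W^u(P)$ and $W^s(Q)$ along this orbit are determined by these derivatives. Hence the intersection is transverse for every $g'$.

\emph{The exponents.} Let $\tilde g=G\circ\phi_{J,O}$ be defined by the same parameters as $g'$. The two maps agree outside a $C\rho$-neighborhood of $O_*$. For large $k$ this neighborhood has area at most $\rho^{1/2}$. Therefore
$$|\lambda_n(g')-\lambda_n(\tilde g)|\le Cn\rho^{1/2}.$$
Let $n$ be the least power of two with $n\ge J^\sigma$. By Theorem \ref{thm:finite}(2),
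$$\E\lambda(g')\ge\E\lambda_n(g')-Cn^{\theta-1}\ge\E\lambda(\tilde g)-Cn\rho^{1/2}-Cn^{\theta-1}.$$
By \textbf{(T2)} the right side tends to $\lambda(g)$.

By Lemma \ref{lem:typ} there is a typical realization $g_k$ with $\lambda(g_k)\ge\E\lambda(g')$. Together with upper semicontinuity, this gives \textbf{(C2)}.

\emph{Condition} \textbf{(C3)}. Let $\Sigma$ be the set of centers of the disks of $\psi$, so that $\#\Sigma\le\rho^{-9/8}$. Put $d=d(x,\Sigma)$.

Suppose that $d\ge\rho^{3/4}$. Then $\psi$ is the identity within distance $d/2$ of $x$, and it moves every point by at most $C\rho\le Cd^{4/3}$. Hence $\Theta_\psi(x)\le C$.

In general, a disk that comes within $d/2$ of $x$ has radius at least $d/C$. So $\|D^2\psi\|\le C/d$ within distance $d/2$ of $x$. Since $\psi$ is uniformly Lipschitz, this gives $\Theta_\psi(x)\le C/d$. Consequently, for a suitable constant $C$,
$$\int\log^+(\Theta_\psi/C)\,dm\le C\rho^{-9/8}\rho^{3/2}\log(1/\rho)\longrightarrow0 .$$
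Write $g_k=G\circ\psi\circ\phi$. The maps $G$ and $\phi$ are uniformly bounded in $C^{1+\alpha}$, and $\alpha\ge\frac13$. Thus $\Theta_{g_k}\le C(1+\Theta_\psi\circ\phi)$. Since $\phi$ preserves area, \textbf{(C3)} follows. \qed

\subsection{Proof of Theorem \ref{thm:giant}}

We may assume that the given neighborhood is contained in $\mathcal A$. By Theorem \ref{thm:create} it contains a typical map $g_1$ with $m(\Hyp(g_1))>1-\eta$ and $\lambda(g_1)>\lambda(g)-\eta$. By \textbf{(P3)} there are saddles $P_1,\dots,P_r$ with
\begin{equation}\label{eq:cover}
m\Big(\bigcup_iH_{g_1}(P_i)\Big)>1-\eta .
\end{equation}
We include in this list a primitive saddle $P=P_1$.

Apply Theorem \ref{thm:connect} successively to all ordered pairs of distinct saddles in the list. At each step replace the current map by a sufficiently late term of the sequence. The new map is typical and lies in the given neighborhood. The saddles, the primitivity of $P$ and the transverse intersections created earlier all persist. The inequality \eqref{eq:cover} persists by Theorem \ref{thm:cont}, and the lower bound on $\lambda$ persists by \textbf{(C2)}.

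Let $g'$ be the final map. By \textbf{(P4)} all classes $H_{g'}(P_i)$ coincide, so $\Lambda=H_{g'}(P)$ has area greater than $1-\eta$.

Since $P$ is primitive, the inclination lemma shows that $W^u(p)\pitchfork W^s(p')\ne\emptyset$ for any two points $p,p'\in P$. Fix $p\in P$. By the inclination lemma again, every $x\in\Lambda$ satisfies $W^u(x)\pitchfork W^s(p)\ne\emptyset$ and $W^s(x)\pitchfork W^u(p)\ne\emptyset$. Thus $\Lambda$ is an ergodic homoclinic class for every power of $g'$. By \textbf{(P5)} all these powers are ergodic on $\Lambda$, and $g'$ is Bernoulli on $\Lambda$. \qed

\end{document}
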